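# Beyond Bogoliubov Dynamics for Singular Interactions, up to the Gross–Pitaevskii Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We approximate the dynamics of $N$ bosons in $\mathbb R^3$ in norm, to arbitrary order in $1/N$, for interactions that are singular or that concentrate as $N\to\infty$. The expansion of Boßmann, Petrat, Pickl and Soffer is extended from bounded potentials to all potentials in $L^p+L^\infty$, $p>3/2$, including the Coulomb potential of either sign. For interactions $N^{3\beta-1}w(N^\beta x)$ of any sign it holds for $\beta<1/2$ and, after a renormalization, for all $\beta<1$. In the Gross–Pitaevskii regime $\beta=1$, for smooth repulsive $w$, a resummed expansion with an $N$-independent number of quasi-particles reaches any prescribed power of $1/N$.

## 1 Introduction

Let $\mathfrak H=L^2(\mathbb R^3)$ and let $\Psi(t)\in\mathfrak H^N_{\rm sym}$ solve

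$$i\partial_t\Psi=H_N\Psi,\qquad H_N=\sum_{j=1}^N(-\Delta_j)+\lambda\sum_{i<j}v(x_i-x_j),\qquad \lambda=\frac1{N-1}.\tag{1.1}$$

Given a condensate wave function $\varphi(t)$, the decomposition of [LNSS],

$$\Psi(t)=\sum_{k=0}^N\varphi(t)^{\otimes(N-k)}\otimes_s\chi^{(k)}(t),\tag{1.2}$$

maps $\Psi(t)$ isometrically to an excitation vector $\chi(t)=(\chi^{(k)}(t))_k$ in the Fock space over $\{\varphi(t)\}^\perp$. For bounded, $N$-independent $v$, Boßmann, Petrat, Pickl and Soffer [BPPS, Theorem 1] proved for every $a$ that

$$\Big\|\chi(t)-\sum_{\ell=0}^a\lambda^{\ell/2}\chi_\ell(t)\Big\|\le C_a(t)\,\lambda^{(a+1)/2},\tag{1.3}$$

where $\chi_0$ is the Bogoliubov evolution. They conjectured extensions to the repulsive Coulomb potential and, at least for small $\beta>0$, to

$$v(x)=N^{3\beta}w(N^\beta x),\qquad 0<\beta\le1.\tag{1.4}$$

We prove both extensions and reach the whole range of $\beta$.

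- For $\beta<1/2$ the same series is asymptotic, in powers of $N^{\beta-1/2}$. A renormalized series is asymptotic for all $\beta<1$, in powers of $N^{(\beta-1)/2}$ (Theorem 1). We need no sign condition on $w$, and neither correlations nor a kinetic energy bound for the initial state.
- Estimate (1.3) holds, with $N$-independent coefficients, for all $v\in L^p+L^\infty$ with $p>3/2$ (Theorem 2).
- At $\beta=1$ the analogue of Theorem 1 fails already at leading order (Corollary 3.2). Nevertheless, for smooth repulsive $w$, truncating the series at $M$ quasi-particles gives an error $O(N^{C-M/128})$ (Theorem 3).

The proofs measure the interaction in space-time norms. In these norms the potential (1.4) has size $N^\beta$, whereas its supremum is of order $N^{3\beta}$. Such estimates are needed only for the coefficients of the expansion. In the comparison with the $N$-body dynamics we can lose a fixed power of $N$, and recover it by expanding further.

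The following earlier results are closest to ours. For (1.4), approximations to any order were known for $\beta<1/12$ [BPaPS]. Ginibre and Velo [GV] expanded the evolution of coherent states, for bounded potentials and a class of unbounded ones.

The leading order is understood much better. It is treated in [LNS] for Coulomb potentials, in [NN] for $\beta<1/2$, and in [BCS, BNNS] for $\beta<1$, repulsive interactions and correlated data. For attractive interactions with $\beta<1/2$, see [Ch]. Caraci, Oldenburg and Schlein [COS] reached $\beta=1$, with error $N^{-1/8}$ for correlated data. They left open whether an explicit rate holds for uncorrelated data, which Corollary 3.2 answers for our class of potentials. Also at $\beta=1$, [CZW] compares the dynamics with an interacting reference evolution up to an error $N^{-5/4}$. For the growth in time of the leading-order error, which we do not address, see [BBM].

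Several of our tools are borrowed.

- Kato smoothing was used for the Coulomb mean-field limit in [FKS]. The many-body smoothing estimates go back to Iorio and O'Carroll [IO] and to Lavine [La].
- The modified Hartree equation follows [BOS, BNNS], and completing the square in the interaction is in the spirit of [FS].
- Our treatment of the pair kernel is related to [GM, NN].
- The cubic operator in Section 5.4 is a linearized variant of the cubic phase of [BBCS, COS].

### Notation

- $\mathcal F$ is the Fock space over $\mathfrak H$, with vacuum $\Omega$, number operator $\mathcal N$ and kinetic energy $\mathcal K=d\Gamma(-\Delta)$. For $r\in\mathbb N_0$, $\mathcal F_r$ has the norm $\|(\mathcal N+1)^r\cdot\|$, and $\mathcal H_r=L^2(\mathbb R^6;\mathcal F_r)$. A family $D_{xy}$ of operators on $\mathcal F$ is also viewed as a map into $\mathcal H_0$.
- In expressions with two variables, $v$, $\omega$ and similar functions are evaluated at $x-y$. We write $\varphi\varphi=\varphi(x)\varphi(y)$, and an unlabelled integral is over $x,y$.
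- For a one-body operator $\kappa$ we put $(\kappa a)_x=\int\kappa(x,z)a_z\,dz$ and $(\kappa a^*)_x=\int\kappa(x,z)a^*_z\,dz$. Moreover, $\operatorname{Re}X=\frac12(X+X^*)$.
- Time runs over a fixed interval $[0,T]$, and $N$ is large. Constants do not depend on $N$ or $t$, but may depend on $T$ and on the order of the approximation.

## 2 Preliminaries

### 2.1 Framework

**Assumption 1.** Let $0\le\beta\le1$, $\nu=N^\beta$ and $3/2<p\le2$. Let $v=v_1+v_2$, where $v_1,v_2$ are real, even, bounded, may depend on $N$, and satisfy

$$\|v_1\|_1+\nu^{3/p-3}\|v_1\|_p+\|v_2\|_\infty\le C.\tag{2.1}$$

No constant will depend on $\|v_1\|_\infty$. The assumption covers (1.4) with $w\in L^1\cap L^\infty$. With $\beta=0$ it covers all truncations of a potential in $L^p+L^\infty$. By interpolation, $\|v_1\|_{6/5}\le C\nu^{1/2}$ and $\|v_1\|_{3/2}\le C\nu$.

We use two schemes.

- **(H)** Put $\omega=0$ and $\Theta=\nu$.
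- **(R)** Put $\Theta=\nu^{1/2}$, and let $\omega$ solve the screened scattering equation

$$(2-2\Delta)\omega=v_1(1-\lambda\omega).\tag{2.2}$$

In both schemes let $f=1-\lambda\omega$, $\tilde v=vf$ and $\varepsilon=\lambda^{1/2}\Theta$.

Splitting the Green function of $2-2\Delta$ at $|x|=1/\nu$ gives $\|(2-2\Delta)^{-1}|v_1|\|_\infty\le C\nu$. Hence a Neumann series in $L^\infty$ solves (2.2) if $\beta<1$. If $v_1\ge0$ and $\beta\le1$, then (2.2) has a solution with $0\le f\le1$, by the maximum principle. In either case

$$|f|\le2,\qquad\|\omega\|_\infty\le C\nu,\qquad\|\omega\|_{H^{1/4}}\le C.\tag{2.3}$$

The last bound follows from $|\hat\omega(\eta)|\le C\langle\eta\rangle^{-2}$.

The condensate solves the Hartree equation for $\tilde v$:

$$i\partial_t\varphi=h\varphi,\qquad h=-\Delta+v_\varphi-\mu,\qquad v_\varphi=\tilde v*|\varphi|^2,\qquad\mu=\tfrac12\langle\varphi,v_\varphi\varphi\rangle.\tag{2.4}$$

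**Assumption 2.** $\|\varphi(0)\|_2=1$ and $\sup_{t\le T}\|\varphi(t)\|_{H^4}\le C$.

For fixed $\varphi(0)\in H^4$ this follows from a bound in $H^1$, and higher regularity persists in the same way. Indeed, $\|v_\varphi\varphi\|_{H^j}\le C_j(1+\|\varphi\|_\infty^2)\|\varphi\|_{H^j}$. The $H^1$ local theory of the cubic Schrödinger equation [Ca], which carries over by Minkowski's inequality, controls $\|\varphi\|_{L^2_tL^\infty_x}$.

Energy conservation gives the $H^1$ bound for every $T$ if $v_1\ge0$ or if $\beta=0$. For attractive interactions with $\beta>0$, the assumption restricts $T$ to times before collapse.

### 2.2 Excitation Hamiltonian

Let $q=1-|\varphi\rangle\langle\varphi|$ and $c_x=(qa)_x$. Put

$$W_0=2\mu-v_\varphi(x)-v_\varphi(y),\qquad W=v+W_0,\qquad\widetilde W=\tilde v+W_0.$$

With $\rho(n)=\sqrt{[1-\lambda n]_+}$ and $\tau(n)=\lambda^{-1}(\rho(n)\rho(n-1)-1)$, define

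$$L_{xy}=\varphi(x)c_y+\varphi(y)c_x,\qquad D_{xy}=\rho(\mathcal N)L_{xy}+\lambda^{1/2}\big(c_xc_y+(\omega+\tau(\mathcal N))\varphi\varphi\big).\tag{2.5}$$

The Bogoliubov Hamiltonian of the potential $\tilde v$ is

$$\mathbb H^{(0)}=e+d\Gamma(h+K_1)+\operatorname{Re}\int K_2\,a_x^*a_y^*.\tag{2.6}$$

Here $K_1=q\widetilde K_1q$ with $\widetilde K_1(x,y)=\varphi(x)\tilde v\,\overline{\varphi(y)}$, and $K_2=(q\otimes q)(\tilde v\varphi\varphi)$. The constant is $e=\frac12\int\omega(\tilde v+\lambda\omega W_0)|\varphi\varphi|^2$.

By [BPPS, Lemma 4.8], $\mathbb H^{(0)}$ generates a unitary propagator $\mathbb U(t)$. It is a Bogoliubov transformation, and it maps the excitation space at time $0$ to the one at time $t$.

**Lemma 2.1.** The excitation vector solves $i\partial_t\chi=\mathbb H\chi$, with the symmetric operator on $\mathcal F$

$$\mathbb H=\mathbb H^{(0)}+\tfrac12\int WD^*D-\tfrac12\int\widetilde WL^*L-\lambda^{1/2}\operatorname{Re}\int\omega W_0\,\overline{\varphi\varphi}\,D.\tag{2.7}$$

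The proof is in Appendix A.

Write $\rho\sim\sum_j\lambda^j\rho_j$ and $\tau\sim\sum_j\lambda^j\tau_j$, with polynomials $\rho_j,\tau_j$ in $n$ of degree at most $j$ and $j+1$, respectively. The remainders after $j$ terms are bounded by $C_j\lambda^j(n+1)^{j+1}$ for all $n\ge0$. This is Taylor's theorem if $\lambda(n+1)\le\frac12$, and a termwise bound otherwise. Thus $D\sim\sum_j\lambda^{j/2}D_j$, where

$$D_0=L,\quad D_1=c_xc_y+(\omega+\tau_0(\mathcal N))\varphi\varphi,\quad D_{2j}=\rho_j(\mathcal N)L,\quad D_{2j+1}=\tau_j(\mathcal N)\varphi\varphi\quad(j\ge1).$$

Since $W-\widetilde W=\lambda v\omega$, we obtain $\mathbb H\sim\sum_n\lambda^{n/2}\mathbb H^{(n)}$, where for $n\ge1$

$$\mathbb H^{(n)}=\tfrac12\sum_{j=0}^n\int WD_j^*D_{n-j}-\operatorname{Re}\int\omega W_0\,\overline{\varphi\varphi}\,D_{n-1}+\tfrac12\delta_{n,2}\int v\omega\,L^*L.\tag{2.8}$$

This is a polynomial of degree at most $n+2$ in the creation and annihilation operators. In scheme (H) these are the Taylor coefficients of the usual excitation Hamiltonian, so on the excitation space they agree with those of [BPPS].

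### 2.3 Initial data

**Assumption 3.** Let $a\in\mathbb N_0$. There are excitation vectors $\chi_0(0),\dots,\chi_a(0)$, possibly depending on $N$, such that

$$\Big\|\chi(0)-\sum_{\ell=0}^a\lambda^{\ell/2}\chi_\ell(0)\Big\|\le C\varepsilon^{a+1},\qquad\|\chi_\ell(0)\|_{\mathcal F_r}\le C_r\Theta^\ell\quad\text{for all }r.$$

This includes the data of [BPPS]. If all moments of $\mathcal N$ in $\chi(0)$ are bounded, it holds for every $a$, with $\chi_0(0)=\chi(0)$ and all other terms zero.

## 3 Results

### 3.1 Norm approximation to any order for β < 1

**Definition 3.1.** Set $\chi_\ell(0)=0$ for $\ell>a$, and define recursively

$$\chi_\ell(t)=\mathbb U(t)\chi_\ell(0)-i\sum_{n=1}^\ell\int_0^t\mathbb U(t)\mathbb U(s)^*\,\mathbb H^{(n)}(s)\chi_{\ell-n}(s)\,ds.$$

**Theorem 1.** Let Assumptions 1–3 hold, with $\beta<1/2$ in scheme (H) or $\beta<1$ in scheme (R). Then, for $t\in[0,T]$, we have $\lambda^{\ell/2}\|\chi_\ell(t)\|\le C_\ell\,\varepsilon^\ell$ and

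$$\Big\|\chi(t)-\sum_{\ell=0}^a\lambda^{\ell/2}\chi_\ell(t)\Big\|\le C_a\,\varepsilon^{a+1}.\tag{3.1}$$

Here $\varepsilon$ is of order $N^{\beta-1/2}$ in scheme (H), and of order $N^{(\beta-1)/2}$ in scheme (R).

### 3.2 Singular potentials

**Theorem 2.** Let $v\in L^p+L^\infty$, $p>3/2$, be real, even and independent of $N$, and define $H_N$ as a form sum. Let $\varphi(0)\in H^4$ be normalized and let $T<\infty$. Let Assumption 3 hold with $\Theta=1$ and with $N$-independent $\chi_\ell(0)$.

Then, for $\ell\le a$, the coefficients $\chi_\ell^R(t)$ of scheme (H) for the potential $v\mathbb 1_{|v|\le R}$ converge as $R\to\infty$. Their limits $\chi_\ell(t)$ are independent of $N$, and (1.3) holds on $[0,T]$.

### 3.3 The Gross–Pitaevskii regime

An $N$-dependent function of a bounded number of variables is *tame* if its $H^j$ norm is at most $C_jN^{j+C_0}$ for all $j$, with $C_0$ independent of $j$.

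An operator on $\mathfrak H$ is *regular* if it has the following two properties, uniformly in $N$.

- It is bounded from $H^s$ to $H^{s+2}$ for every $s\in\mathbb R$.
- Its kernel is $O(1)$ in $H^{1/4}(\mathbb R^6)$ and $O(N^j)$ in $H^j(\mathbb R^6)$ for all $j\in\mathbb N$.

**Assumption 4.** Let $v=v_1=N^3w(N\cdot)$, where $0\le w\in C_c^\infty$ is radial and non-increasing, and use scheme (R). Let $\varphi(0)\in\bigcap_jH^j$ be fixed and normalized. Let

$$S_0=\exp\Big(\tfrac12\int\kappa\,a_x^*a_y^*-{\rm h.c.}\Big)$$

with $\kappa$ regular and symmetric. Let $\xi\in\mathcal F$ be normalized and tame, with at most $n_0$ particles.

For $\kappa=0$ and $\xi=\Omega$, the vector $S_0\xi$ describes the product state. The choice $\kappa=-(q\otimes q)(\omega\varphi\varphi)$ gives the short-scale correlation structure.

For $M\ge\max\{n_0,2\}$, let $\xi_M$ solve

$$i\partial_t\xi_M=\mathbb 1_{\mathcal N\le M}\,S_0^*\mathbb U(t)^*\Big(\sum_{n=1}^M\lambda^{n/2}\mathbb H^{(n)}\Big)\mathbb U(t)S_0\,\xi_M,\qquad\xi_M(0)=\xi.\tag{3.2}$$

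This is a linear equation for at most $M$ particles. Its generator is bounded, and is explicit in terms of $\omega$, $\varphi$ and the Bogoliubov map (4.2).

**Theorem 3.** Under Assumption 4, for every $T<\infty$ and $t\in[0,T]$,

$$\|\chi(t)-\mathbb U(t)S_0\xi_M(t)\|\le\|\chi(0)-S_0\xi\|+C_M\,N^{3-(M-n_0)/128}.\tag{3.3}$$

**Corollary 3.2.** Let Assumption 4 hold.

(a) We have $\|\chi(t)-\mathbb U(t)S_0\Omega\|\le\|\chi(0)-S_0\Omega\|+CN^{-1/17}$. In particular, this applies to product states.

(b) If $w\ne0$, there are data $\chi(0)$ with exactly two excitations such that $\liminf_N\sup_{t\le T}\|\chi(t)-\mathbb U(t)\chi(0)\|>0$.

**Remark 3.3.**

(a) By (1.2), all these estimates are norm approximations of $\Psi(t)$.

(b) Corollary 3.2(b) shows that the range $\beta<1$ in Theorem 1 is optimal. At $\beta=1$, collisions between excitations must be summed to all orders, and (3.2) does this.

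(c) We do not know whether Theorem 3 holds for all $w\ge0$. Monotonicity is used only in (5.5). The exponents $1/128$ and $1/17$ are not optimized.

(d) Compared with [BPPS], we work in three dimensions only, need a more regular condensate, and do not track the dependence on $T$. We do not prove that trapped ground states satisfy our assumptions when $\beta>0$.

## 4 Bogoliubov Transformations

Write $h_1=h+K_1=-\Delta+B$, and let $u(t)$ be the propagator of $h_1$. For Theorem 1 take $S_0=1$. We work in the frame

$$S(t)=\mathbb U(t)S_0\Gamma(u(t))^*,$$

in which the quadratic part of the generator conserves the particle number. Indeed, $\Phi=S^*\chi$ solves

$$i\partial_t\Phi=\big(d\Gamma(h_1)+S^*(\mathbb H-\mathbb H^{(0)})S\big)\Phi.\tag{4.1}$$

We have $(\mathbb US_0)^*a\,\mathbb US_0=Ua+Va^*$, where

$$i\partial_tU=h_1U+K_2\overline V,\qquad i\partial_tV=h_1V+K_2\overline U,\qquad UU^*=1+VV^*.\tag{4.2}$$

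Consequently

$$d:=S^*cS=a+\mathsf pa+\mathsf sa^*,\qquad\mathsf p=qUu^*-1,\qquad\mathsf s=qVu^T.$$

Normal ordering $d_xd_y$ gives

$$S^*D_1S=a_xa_y+\zeta+E_{xy},\qquad\zeta=q\alpha q^T+\omega\varphi\varphi,\qquad\alpha=UV^T.\tag{4.3}$$

Here $E$ is the sum of $S^*\tau_0(\mathcal N)S\,\varphi\varphi$ and of normal-ordered quadratic terms, each containing a factor $\mathsf p$ or $\mathsf s$.

Put $m=(1+|v_1|)^{1/2}$, so that $|W|\le Cm^2$.

**Lemma 4.1.** Under the hypotheses of Theorem 1 or Theorem 3:

(a) $\mathsf p$ and $\mathsf s$ are bounded in the norm $\|\cdot\|_*=\|\cdot\|_{L^2\to H^2}+\|\cdot\|_{\rm HS}$. Moreover, $S$ and $S^*$ are bounded on every $\mathcal F_r$.

(b) $\|m\zeta\|_{L^2([0,T]\times\mathbb R^6)}\le C\Theta$.

(c) Under Assumption 4, the operators $\mathsf p$, $\mathsf s$, $U-u$ and $V$ are regular, and the bound in (b) improves to $CN^{7/16}$.

*Proof.* By Assumption 2 and Young's inequality, $B$ and $K_2$ are bounded on $L^2$ and on $H^2$. By Gronwall's lemma, so are $u$, $u^*$, $U$ and $V$.

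**Step 1.** Define the kernel $k=-(2-\Delta_x-\Delta_y)^{-1}K_2$. We claim that $\|k\|_*+\|\dot k\|_*\le C$.

Write $K_2=v_1f\varphi\varphi+K'$. Both $K'$ and $\dot K'$ are bounded in $L^2(\mathbb R^6)$, so their contributions are bounded in $H^2(\mathbb R^6)$. The Fourier transforms of the remaining contributions to $k$ and $\dot k$ are bounded by

$$\frac{C\varrho(\eta+\eta')}{2+|\eta|^2+|\eta'|^2},\qquad\varrho=(|\hat\varphi|+|\partial_t\hat\varphi|)*|\hat\varphi|.\tag{4.4}$$

Since $\varphi$ and $\dot\varphi$ are bounded in $H^2$, $\varrho$ is bounded in $L^1\cap L^2$. Young's inequality gives the bound from $L^2$ to $H^2$, and integration gives the Hilbert–Schmidt bound.

**Step 2.** Let $R=(B-1)k+k(\overline B-1)-i\dot k$. By (4.2),

$$i\partial_t(V-k\overline U)=h_1(V-k\overline U)+R\overline U+k\overline{K_2}V,\qquad i\partial_t(U-u)=h_1(U-u)+K_2\overline V.$$

Duhamel's formula and Step 1 bound $\|V\|_*$, and then $\|U-u\|_*$. This proves the first part of (a).

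A Bogoliubov transformation and its inverse are bounded on $\mathcal F_r$ in terms of $\|U\|$ and $\|V\|_{\rm HS}$ [BPPS, Lemma 4.4]. This gives the second part.

**Step 3.** Write

$$\zeta=(\alpha-k)+(k+\omega\varphi\varphi)+(q\alpha q^T-\alpha).$$

The last term is a sum of tensor products of $\varphi$ with functions bounded in $L^2$. It contributes $O(1)$ to (b).

The first term solves

$$i\partial_t(\alpha-k)=h_1(\alpha-k)+(\alpha-k)\overline{h_1}+R+K_2\overline VV^T+VV^*K_2.\tag{4.5}$$

This is a free two-body Schrödinger equation with data and source bounded in $L^2(\mathbb R^6)$. By Lemma 5.1 below, it contributes $O(\nu^{1/2})$.

For the middle term we use Sobolev's inequality in the variable $x-y$. In scheme (H) we have $\|k\|_{H^1}\le C(1+\|v_1\|_{6/5})$, and therefore

$$\|mk\|_2\le C(1+\|v_1\|_{3/2})^{1/2}\|k\|_{H^1}\le C\nu.$$

In scheme (R), equation (2.2) gives

$$(2-\Delta_x-\Delta_y)(k+\omega\varphi\varphi)=-K'-2\nabla\omega\cdot(\nabla_x-\nabla_y)\varphi\varphi-\omega(\Delta_x+\Delta_y)\varphi\varphi.$$

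The right side is bounded in $H^{-3/4}(\mathbb R^6)$ by (2.3). For the gradient term, use

$$\|F(x-y)\psi_1(x)\psi_2(y)\|_{H^{-3/4}}\le C\|F\|_{H^{-3/4}}\|\psi_1\|_{H^3}\|\psi_2\|_2.$$

So $k+\omega\varphi\varphi$ is bounded in $H^{5/4}\subset L^{12}_{x-y}L^2_{x+y}$. It contributes at most $C(1+\|v_1\|_{6/5})^{1/2}\le C\nu^{1/4}$. This proves (b).

**Step 4.** Under Assumption 4, $\varphi$ is bounded in every $H^j$. Hence $B$, $K_2$, $q$, $u$, $u^*$, $U$ and $V$ are bounded on every $H^s$. Regular operators form a two-sided ideal among such operators, closed under transposition and conjugation. In particular, $U(0)-1$ and $V(0)$ are regular.

Differentiate (2.2) and use that $v$ is supported in a ball of radius $C/N$. By induction, the derivatives of $\omega$ of order $j$ are $O(N^{1+j})$ in $L^\infty$. Hence $\|\tilde v\|_{H^j}\le C_jN^{j+3/2}$. Together with (4.4), where $\varrho$ now has bounded moments of all orders in $L^1\cap L^2$, this shows that $k$ and $\dot k$ are regular. Step 2 then gives the first claim in (c).

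The data and source in (4.5) are now bounded in $H^{1/4}$. Split $\alpha-k$ at frequency $N^{1/4}$. The high frequencies contribute $O(N^{1/2-1/16})$ by Lemma 5.1. The low frequencies contribute $O(N^{3/8})$ by Bernstein's inequality in $x-y$. ∎

By (a), $\sup_x\|\mathsf p(x,\cdot)\|_2\le C$, and hence $\sup_y\int m^2\|\mathsf p(x,\cdot)\|_2^2\,dx\le C$. The same holds for $\mathsf s$, and with $|\varphi(x)|$ in place of $\|\mathsf p(x,\cdot)\|_2$.

The standard bounds for $a$ and $a^*$ therefore show that for each $r$ there is an $r'$ with

$$\|mE\Phi\|_{\mathcal H_r}+\|mS^*D_jS\Phi\|_{\mathcal H_r}\le C\|\Phi\|_{\mathcal F_{r'}}\qquad(j\ne1).\tag{4.6}$$

The adjoints obey the corresponding bounds from $\mathcal H_{r'}$ to $\mathcal F_r$. The same estimates hold for $D_1$ without the factor $m$. They also hold for the Taylor remainders of $D$ of order at least two, divided by their power of $\lambda$.

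## 5 Proofs

### 5.1 Auxiliary estimates

Let $g=|v_1|^{1/2}$ and $g_{ij}=g(x_i-x_j)$.

**Lemma 5.1.** Let $I$ be an interval, and put $\mathfrak s=\min\{\nu,\ \nu^{3-3/p}|I|^{1-3/(2p)}\}$. Suppose that $i\partial_t\psi=-\Delta\psi+F+g_{kl}G$ on $I\times\mathbb R^{3n}$, with initial value $\psi_0$. Then, uniformly in $n$ and in the pairs $ij$, $kl$,

$$\|\psi\|_{L^\infty L^2}+\mathfrak s^{-1/2}\|g_{ij}\psi\|_{L^2L^2}\le C\big(\|\psi_0\|+\|F\|_{L^1L^2}+\mathfrak s^{1/2}\|G\|_{L^2L^2}\big).$$

*Proof (following [IO]).* On $L^2(\mathbb R^3)$, the dispersive estimate and Hölder's inequality give

$$\|g(\cdot-x)e^{it\Delta}g(\cdot-y)\|\le C\min\{|t|^{-3/2}\|v_1\|_1,\ |t|^{-3/(2p)}\|v_1\|_p\}.$$

The integral of the right side over $|t|\le|I|$ is at most $C\mathfrak s$.

The same bound holds for $g_{12}e^{it\Delta}g_{12}$, by passing to relative coordinates. It also holds for $g_{12}e^{it\Delta}g_{13}$, because $\Delta_3$ commutes with $g_{12}$ and $\Delta_2$ commutes with $g_{13}$.

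Young's inequality in time, a $TT^*$ argument and Minkowski's inequality now give every claim except the $L^2$–$L^2$ bound for disjoint pairs. For this bound, let $\Delta'=\Delta_3+\Delta_4$ and write

$$\langle G'(t),g_{12}e^{i(t-s)\Delta}g_{34}G(s)\rangle=\langle g_{34}e^{-i(t-s)\Delta'}G'(t),\ g_{12}e^{i(t-s)(\Delta-\Delta')}G(s)\rangle.$$

Apply Cauchy–Schwarz in $(s,t)$. Then use the homogeneous estimate in $s$ for the first factor and in $t$ for the second. ∎

Let $A_{xy}=\nu^{-1/2}g\,a_xa_y$, and define

$$\|\Phi\|_{\mathcal X_r}=\|\Phi\|_{L^\infty\mathcal F_r}+\|A\Phi\|_{L^2\mathcal H_r},\qquad\|F\|_{\mathcal Y_r}=\inf_{F=F'+A^*G}\big(\|F'\|_{L^1\mathcal F_r}+\|G\|_{L^2\mathcal H_r}\big).$$

We say that a map between such scales of spaces is $O(\delta)$ if, for every $r$, it is bounded by $C_r\delta$ from some index $r'$ to the index $r$.

**Lemma 5.2.** The solution map $(\Phi(0),F)\mapsto\Phi$ of $i\partial_t\Phi=d\Gamma(h_1)\Phi+F$ is $O(1)$ from $\mathcal F\times\mathcal Y$ to $\mathcal X$.

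*Proof.* Work in the $n$-particle sector. There $A^*G$ is $\nu^{-1/2}\sqrt{n(n-1)}$ times an average of terms $g_{kl}G_{kl}$ with $\|G_{kl}\|=\|G\|$. Thus Lemma 5.1 bounds the solution $\Phi'$ of the equation with $B=0$, with a constant polynomial in $n$.

The difference $\Phi-\Phi'$ solves the equation for $d\Gamma(h_1)$ with source $d\Gamma(B)\Phi'$. Unitarity therefore gives $\sup_t\|\Phi\|\le C(n+1)\sup_t\|\Phi'\|$. Now apply Lemma 5.1 again, with $d\Gamma(B)\Phi$ as an additional source, and sum over $n$. ∎

### 5.2 Proof of Theorem 1

**Step 1: the coefficients.** By (4.3), (4.6) and Lemma 4.1(b), the map $mS^*D_1S:\mathcal X\to L^2\mathcal H$ is $O(\Theta)$. So is its adjoint, as a map $L^2\mathcal H\to\mathcal Y$. For $j\ne1$ the corresponding maps are $O(1)$.

Moreover, $\|\omega W_0\varphi\varphi\|_2\le C$ and $|v\omega|\le C\Theta^2m^2$. Hence (2.8) gives

$$S^*\mathbb H^{(n)}S=O(\Theta^{\min\{n,2\}}):\mathcal X\to\mathcal Y.\tag{5.1}$$

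The vectors $\Phi_\ell=S^*\chi_\ell$ solve

$$i\partial_t\Phi_\ell=d\Gamma(h_1)\Phi_\ell+\sum_{n=1}^\ell S^*\mathbb H^{(n)}S\,\Phi_{\ell-n}.$$

Lemma 5.2 and induction on $\ell$ yield, for all $\ell$ and $r$,

$$\|\chi_\ell\|_{L^\infty\mathcal F_r}\le C\Theta^\ell,\qquad\|mD_1\chi_\ell\|_{L^2\mathcal H_r}\le C\Theta^{\ell+1}.\tag{5.2}$$

**Step 2: a crude bound on the exact solution.** Let $|I|\le1/N$ and $y=\|g_{12}\Psi\|_{L^2(I;L^2)}$. This is finite because $v$ is bounded. Lemma 5.1, applied to (1.1), gives

$$y\le C\mathfrak s^{1/2}+CN\mathfrak s\,y.$$

Choose $|I|$ to be a negative power of $N$ such that $CN\mathfrak s\le\frac12$. Summing over such intervals bounds $\|g_{12}\Psi\|_{L^2([0,T];L^2)}$ by a power of $N$.

By (A.1), $a_xa_y\Psi$ corresponds to $P_{xy}\chi$. On vectors with at most $N$ particles, $\|m(P-D_1)\|\le CN$. Hence

$$\|mD_1\chi\|_{L^2\mathcal H_0}\le CN^{C_0},\tag{5.3}$$

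where $C_0\ge1$ depends only on $p$.

**Step 3: comparison.** For $a'>a$ let $\chi'=\chi-\sum_{\ell\le a'}\lambda^{\ell/2}\chi_\ell$. Then

$$i\partial_t\chi'=\mathbb H\chi'+\sum_{\ell\le a'}\lambda^{\ell/2}\,\mathbb E_{a'-\ell}\,\chi_\ell,\qquad\mathbb E_j=\mathbb H-\sum_{n\le j}\lambda^{n/2}\mathbb H^{(n)}.$$

Insert the expansion of $D$ up to order $j+1$, with remainder, into (2.7). This writes $\mathbb E_j$ as a finite sum of terms of the kind occurring in $\lambda^{n/2}\mathbb H^{(n)}$ with $n>j$. In some of them, factors $D_i$ with $i\ge2$ are replaced by remainders that also obey (4.6).

Move a left factor $D_1^*$, when there is one, to the other side of the scalar product. By (5.2),

$$\int_0^T|\langle\chi',\mathbb E_j\chi_\ell\rangle|\,dt\le C\varepsilon^{j+1}\Theta^\ell\big(\|\chi'\|_{L^\infty\mathcal F}+\|mD_1\chi'\|_{L^2\mathcal H_0}\big).$$

The bracket is at most $CN^{C_0}$, by (5.2) and (5.3).

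For fixed $N$, the symmetric operator $\mathbb H-d\Gamma(h)$ is bounded from $\mathcal F_2$ to $\mathcal F$. So we may differentiate $\|\chi'\|^2$ in the interaction picture of $d\Gamma(h)$, and we obtain

$$\|\chi'(t)\|^2\le C\varepsilon^{2(a+1)}+CN^{C_0}\varepsilon^{a'+1}.$$

Since $\varepsilon$ is of the order of a negative power of $N$, we can choose $a'$ so that the first term dominates. By (5.2), the terms with $a<\ell\le a'$ are $O(\varepsilon^{a+1})$. This proves (3.1). ∎

### 5.3 Proof of Theorem 2

We may assume $p\le2$. The potentials $v^R=v\mathbb 1_{|v|\le R}$ satisfy Assumptions 1 and 2 with $\beta=0$, uniformly in $R$. Hence Theorem 1 holds for the corresponding excitation vectors $\chi^R$, uniformly in $R$, at every order $\ell\le a$.

As $R\to\infty$, we have $v^R-v\to0$ in $L^1\cap L^{3/2}$. The Hartree solutions therefore converge in $L^2$, by Gronwall's lemma. For fixed $N$ the Hamiltonians converge in the norm resolvent sense. Thus $\chi^R(t)\to\chi(t)$ for fixed $N$.

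Suppose that $\chi_j^R(t)$ converges for all $j<\ell$. Theorem 1 at order $\ell$ gives

$$\limsup_{R,R'\to\infty}\|\chi_\ell^R(t)-\chi_\ell^{R'}(t)\|\le C\lambda^{1/2}.$$

The left side does not depend on $N$, so it vanishes. By induction, all coefficients with $\ell\le a$ converge. Letting $R\to\infty$ in (3.1) completes the proof. ∎

### 5.4 Proof of Theorem 3

The vectors constructed below have an $N$-independent number of particles, on which the constants may depend. We therefore drop the index $r$.

We now normalize $A=(\lambda v)^{1/2}a_xa_y$, which gives equivalent norms. We put $\mathsf L=v^{1/2}S^*LS$. Then $\|\mathsf L\|\le C$ and $\|A\|\le CN$. Define

$$\mathcal G=d\Gamma(h_1)+\sum_{n=1}^M\lambda^{n/2}S^*\mathbb H^{(n)}S,\qquad\mathcal G_0=d\Gamma(h_1)+\tfrac12A^*A.$$

By (2.8), (4.3), (4.6) and Lemma 4.1(c),

$$\mathcal G=\mathcal G_0+\tfrac12A^*\mathsf L+\tfrac12\mathsf L^*A+\tfrac12\mathsf L^*\lambda\omega\mathsf L+\mathcal E,\qquad\mathcal E=O(N^{-1/16}):\mathcal X\to\mathcal Y.\tag{5.4}$$

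By (5.1), the terms of $\mathcal E$ with $n\ge3$ are even $O(N^{1-n/2})$.

Let $\Lambda=N^{1/8}$, and let $\Pi_\Lambda$ project onto frequencies at most $\Lambda$. Put

$$Q_x=\Lambda^{1/2}\varphi(x)\big((1-\Pi_\Lambda)a\big)_x,\qquad\|\Xi\|_{\mathcal X^+}=\|\Xi\|_{\mathcal X}+\|Q\Xi\|_{L^2([0,T]\times\mathbb R^3;\mathcal F)}.$$

We first estimate the propagator $\mathcal U_0$ of $\mathcal G_0$.

**Lemma 5.3.** Let $i\partial_t\Xi=\mathcal G_0\Xi+F$, with $\Xi(0)$ and $F$ tame uniformly in time. Then $\Xi$ is tame, and for every $\delta>0$

$$\|\Xi\|_{\mathcal X^+}\le C_\delta N^\delta\big(\|\Xi(0)\|+\|F\|_{\mathcal Y}\big)+O(N^{-\infty}).$$

*Proof.* On the $n$-particle sector, $\mathcal G_0=\mathsf h_n+d\Gamma(B)$ with $\mathsf h_n=-\Delta+\lambda\sum_{i<j}v(x_i-x_j)$. A dilation turns $N^{-2}\mathsf h_n$ into

$$\mathsf h=-\Delta+\mathsf V,\qquad\mathsf V=\lambda N\sum_{i<j}w(x_i-x_j).$$

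Hence the norms $\|(1+N^{-2}\mathsf h_n)^j\cdot\|$ and $\|(1-N^{-2}\Delta)^j\cdot\|$ are equivalent, uniformly in $N$. The operator $d\Gamma(B)$ is bounded in the latter norms, so $\Xi$ is tame by Gronwall's lemma.

*Homogeneous estimate.* Following Lavine [La], let $\Sigma=\sum_{i<j}\langle x_i-x_j\rangle$ and $\mathcal M=i[-\Delta,\Sigma]$. Then

$$i[\mathsf h,\mathcal M]=-4\nabla\cdot(\nabla^2\Sigma)\nabla-\Delta^2\Sigma-2\nabla\Sigma\cdot\nabla\mathsf V.$$

The function $\Sigma$ is convex and symmetric. Comparing $\nabla\Sigma$ at a point and at its image under $x_k\leftrightarrow x_l$ gives $(x_k-x_l)\cdot(\nabla_k\Sigma-\nabla_l\Sigma)\ge0$. Since $w$ is radial and non-increasing, it follows that $\nabla\Sigma\cdot\nabla\mathsf V\le0$. Also $\Delta^2\langle x\rangle=-15\langle x\rangle^{-7}$ on $\mathbb R^3$. Therefore

$$i[\mathsf h,\mathcal M]\ge60\sum_{i<j}\langle x_i-x_j\rangle^{-7}\ge c\,\mathsf V.\tag{5.5}$$

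Integrate this in time, use $|\langle\psi,\mathcal M\psi\rangle|\le C\|\psi\|\|\mathsf h^{1/2}\psi\|$, and undo the dilation. With $\Pi=\mathbb 1(\mathsf h_n\le N^{2+2\delta})$ we get

$$\|A\Pi e^{-it\mathsf h_n}\psi\|_{L^2\mathcal H}\le CN^{\delta/2}\|\psi\|.$$

*Retarded estimate.* Let $H$ be self-adjoint. Suppose that, for $i=1,2$,

$$\|B_i(t)e^{-itH}\psi\|_{L^2(0,T)}\le b_i\|\psi\|,\qquad\|B_i(t)\|\le CNb_i.$$

Then the map

$$G\mapsto B_1(t)\int_0^te^{-i(t-s)H}B_2(s)^*G(s)\,ds$$

has norm at most $Cb_1b_2\log N$ on $L^2(0,T)$.

To see this, decompose the triangle $s<t$ dyadically, as in [CK]. This gives $O(\log N)$ generations of squares, and a remainder in the strip $|t-s|\le TN^{-2}$. Each generation is a direct sum of operators of norm at most $b_1b_2$. The strip contributes $Cb_1b_2$.

Take $B_1=B_2=A\Pi$ and $H=\mathsf h_n$. For $B=0$, this bounds $\|\Pi\Xi\|_{\mathcal X}$ with a loss $N^\delta\log N$. Tameness gives $\|(1-\Pi)\Xi\|_{\mathcal X}=O(N^{-\infty})$. The term $d\Gamma(B)$ is then included as in Lemma 5.2, at the price of squaring the loss.

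*Local smoothing.* For every unit cube $\mathsf C$, the estimate of [CS] states that

$$\|(1-\Delta)^{1/4}e^{it\Delta}\psi\|_{L^2([0,T]\times\mathsf C)}\le C\|\psi\|.$$

Summing over a tiling by unit cubes, we have $\sum_{\mathsf C}\|\varphi\|^2_{L^\infty([0,T]\times\mathsf C)}\le C\|\varphi\|^2_{H^1_tH^2_x}$. Hence $\|Qe^{-it\mathcal K}\psi\|_{L^2}\le C\|\psi\|$.

Now $\Xi$ solves the free equation with source $F+d\Gamma(B)\Xi+\frac12A^*A\Xi$, whose $\mathcal Y$-norm has just been bounded. The retarded estimate with $B_1=Q$, $B_2=A$ and $H=\mathcal K$ bounds $Q\Xi$. Since $\delta$ is arbitrary, the lemma follows. ∎

Next we remove the term $A^*\mathsf L$, which is not small and can raise the particle number. Put

$$\theta_x=\varphi(x)(\Pi_\Lambda d)_x,\qquad J=-\lambda^{1/2}\int\omega\,a_x^*a_y^*\,\theta_{(x+y)/2},\qquad\mathsf L_\flat=2v^{1/2}\theta_{(x+y)/2}.$$

**Lemma 5.4.** The map $J$ is $O(1)$ on $\mathcal X$. It is $O(N^{-1/16})$ on $\mathcal F$ and on $\mathcal Y$. Moreover,

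$$(i\partial_t-\mathcal G)(1+J)=(1+J)(i\partial_t-\mathcal G_0)-\mathcal R,\qquad\mathcal R=\tfrac12\mathsf L^*A+\mathcal R',$$

where $\mathcal R'=O(N^{-1/16}):\mathcal X^+\to\mathcal Y$. Both $J$ and $\mathcal R$ preserve tameness.

*Proof.* Call an operator small if it is $O(N^{-1/16})$. Note that $\lambda^{1/2}\Lambda^{7/2}$ and $\Lambda^{-1/2}$ are both of this order.

Write $\theta=\mathsf ga+\mathsf g'a^*$, with $\mathsf g=\varphi\Pi_\Lambda(1+\mathsf p)$ and $\mathsf g'=\varphi\Pi_\Lambda\mathsf s$. The operators $\mathsf p,\mathsf s$ are bounded on every $H^s$. By (4.2), their time derivatives are bounded from $H^{s+2}$ to $H^s$. Therefore

$$\|\mathsf g\|_{H^j(\mathbb R^6)}\le C_j\Lambda^{j+3/2},\qquad\|\dot{\mathsf g}\|_{H^j(\mathbb R^6)}\le C_j\Lambda^{j+7/2},\tag{5.6}$$

and likewise for $\mathsf g'$. Since $\|\omega\|_2\le C$, the operators $J$, $\dot J$ and $[d\Gamma(B),J]$ are small in operator norm. Also $\|\mathsf L_\flat\|\le C$, because $\|v\|_1\le C$ and $\theta$ is bounded from $\mathcal F$ to $L^2(\mathbb R^3;\mathcal F)$.

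*(i) The map $\mathsf L-\mathsf L_\flat:\mathcal X^+\to L^2\mathcal H$ is small.* On the support of $v$ we have $|x-y|\le C/N$. With $X=(x+y)/2$, write

$$\varphi(x)d_y-\theta_X=(\varphi(x)-\varphi(y))d_y+\varphi(y)\big((1-\Pi_\Lambda)d\big)_y+(\theta_y-\theta_X).$$

The first term contributes $O(1/N)$. The last contributes $O(\Lambda^{5/2}/N)$, by (5.6). The middle term equals $\Lambda^{-1/2}Q_y$ plus terms containing $\mathsf p$ or $\mathsf s$. These are $O(\Lambda^{-1/2})$, by Lemma 4.1(a) and the bound

$$\|\varphi(1-\Pi_\Lambda)(1-\Delta)^{-1}\|_{\rm HS}\le C\Lambda^{-1/2}.$$

*(ii) The operators $[A^*,J]$ and $[A,J]+\lambda\omega\mathsf L_\flat$ are small in operator norm.* We have $[A,a(\psi)]=0$ and $\|[A,a^*(\psi)]\|\le C\lambda^{1/2}\|\psi\|_\infty$. By (5.6) and Sobolev's inequality, the terms in which $A$ or $A^*$ is commuted with $\theta$ are $O(\lambda\Lambda^{7/2})$. This settles $[A^*,J]$.

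In $[A,J]$, the double contraction with $a^*a^*$ equals $-\lambda\omega\mathsf L_\flat$. A single contraction, applied to $\Xi$, has squared norm at most

$$C\lambda^2\int v(x-y)\,\omega(x-z)^2\,\|a_y\theta_{(x+z)/2}\Xi\|^2\,dx\,dy\,dz\le C\lambda^2\int\sup_X\|a_y\theta_X\Xi\|^2\,dy.$$

By Sobolev's inequality in $X$ and (5.6), this is at most $C\lambda^2\Lambda^7\|\Xi\|^2$.

The identities $AJ=JA+[A,J]$ and $JA^*=A^*J-[A^*,J]$ now give the bounds on $J$ in $\mathcal X$ and $\mathcal Y$.

*(iii) The map $[\mathcal G_0-i\partial_t,J]+\frac12A^*\mathsf L_\flat:\mathcal X\to\mathcal Y$ is small.* Use $\Delta_x+\Delta_y=2\Delta_{x-y}+\frac12\Delta_X$ and $-2\Delta\omega=v(1-\lambda\omega)-2\omega$. By (5.6),

$$[\mathcal K,J]=-\tfrac12A^*(1-\lambda\omega)\mathsf L_\flat+\text{small}.$$

By (ii),

$$\tfrac12[A^*A,J]=\tfrac12A^*[A,J]+\tfrac12[A^*,J]A=-\tfrac12A^*\lambda\omega\mathsf L_\flat+\text{small}.$$

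Adding these two identities proves (iii).

Now $\mathcal R=[\mathcal G_0-i\partial_t,J]+(\mathcal G-\mathcal G_0)(1+J)$. By (5.4),

$$\mathcal R'=\Big([\mathcal G_0-i\partial_t,J]+\tfrac12A^*\mathsf L\Big)+\tfrac12\mathsf L^*(\lambda\omega\mathsf L+AJ)+\tfrac12(A^*+\mathsf L^*\lambda\omega)\mathsf LJ+\mathcal E(1+J).$$

Each of these four terms is small, by (i)–(iii) and $0\le\lambda\omega\le1$.

Finally, by their definitions, $J$ and $\mathcal R$ are finite sums of compositions of the following operations:

- derivatives;
- one-body operators bounded on every $H^j$;
- tensor products and contractions with tame kernels;
- multiplication by $W$, $v$, $\omega$ or $W_0$, whose derivatives of order $j$ are $O(N^{3+j})$.

Each of these preserves tameness. ∎

**Construction of an approximate solution.** Fix a large integer $K$, and let $\xi'=\sum_{j=0}^K(-J(0))^j\xi$. Put $\Xi_0=\mathcal U_0(t)\xi'$ and $F_0=0$. For $j\ge0$ define

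$$F_{j+1}=\mathcal R\Xi_j-JF_j,\qquad(i\partial_t-\mathcal G_0)\Xi_{j+1}=F_{j+1},\qquad\Xi_{j+1}(0)=0.$$

All these vectors are tame and have a bounded number of particles. For $\widetilde\Phi=(1+J)\sum_{j=0}^K\Xi_j$, Lemma 5.4 gives a telescoping sum:

$$(i\partial_t-\mathcal G)\widetilde\Phi=-F_{K+1},\qquad\widetilde\Phi(0)=\xi-(-J(0))^{K+1}\xi.\tag{5.7}$$

We estimate with the weight $\mathsf w=N^{\gamma\mathcal N}$, where $\gamma=1/128$. Projections onto particle sectors are bounded in all our norms. Hence an operator that raises $\mathcal N$ by at most $n\in\mathbb Z$ acquires at most a factor $CN^{\gamma n}$ under conjugation with $\mathsf w$. There are three cases.

- The term $\mathsf L^*A$ is $O(1)$ and lowers $\mathcal N$ by at least one.
- The terms $\lambda^{n/2}S^*\mathbb H^{(n)}S(1+J)$ with $n\ge3$ are $O(N^{1-n/2})$ and raise $\mathcal N$ by at most $n+5$.
- The rest of $\mathcal R$, and $J$ itself, are $O(N^{-8\gamma})$ and raise $\mathcal N$ by at most seven.

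In all three cases we gain a factor $N^{-\gamma}$. Therefore

$$\|\mathsf wF_{j+1}\|_{\mathcal Y}\le CN^{-\gamma}\big(\|\mathsf w\Xi_j\|_{\mathcal X^+}+\|\mathsf wF_j\|_{\mathcal Y}\big).$$

Since $\mathcal G_0$ commutes with $\mathsf w$, Lemma 5.3 with $\delta=\gamma/4$ gives by induction

$$\|\mathsf wF_j\|_{\mathcal Y}\le C_jN^{\gamma(n_0-3j/4)},\qquad\|\mathsf w\Xi_j\|_{\mathcal X^+}\le C_jN^{\gamma(n_0+1/4-3j/4)}.\tag{5.8}$$

Recall that $\|F\|_{L^1\mathcal F}\le CN\|F\|_{\mathcal Y}$. We can thus choose $K$ so large that both errors in (5.7) are $O(N^{-M})$, in $L^1\mathcal F$ and in $\mathcal F$ respectively. Moreover, (5.8) gives

$$\|\widetilde\Phi\|\le CN^{\gamma(n_0+1)},\qquad\|\mathbb 1_{\mathcal N>M}\widetilde\Phi\|\le CN^{-\gamma(M-n_0)}.$$

**Conclusion.** The exact generator in (4.1) equals $\mathcal G+S^*\mathbb E_MS$. Since $\|W\|_\infty\le CN^3$,

$$\|\mathbb E_MS\widetilde\Phi\|\le CN^3\lambda^{(M+1)/2}\|\widetilde\Phi\|\le CN^{3-\gamma(M-n_0)}.$$

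The generator is symmetric, so

$$\|S^*\chi(t)-\widetilde\Phi(t)\|\le\|\chi(0)-S_0\xi\|+CN^{3-\gamma(M-n_0)}.\tag{5.9}$$

By (3.2), the vector $\Phi_M=\Gamma(u)\xi_M$ solves $i\partial_t\Phi_M=\mathbb 1_{\mathcal N\le M}\mathcal G\Phi_M$. The vector $\mathbb 1_{\mathcal N\le M}\widetilde\Phi$ solves the same equation up to the error in (5.7) and the term $\mathbb 1_{\mathcal N\le M}\mathcal G\mathbb 1_{\mathcal N>M}\widetilde\Phi$. The norm of this term is at most $CN^{3-\gamma(M-n_0)}$. By unitarity,

$$\|\Phi_M-\widetilde\Phi\|\le CN^{3-\gamma(M-n_0)}.$$

Since $S\Phi_M=\mathbb US_0\xi_M$, this and (5.9) prove (3.3). ∎

### 5.5 Proof of Corollary 3.2

Fix $M$ so large that the last term in (5.9) is $O(1/N)$.

(a) Take $\xi=\Omega$, and estimate the same iteration without the weight $\mathsf w$. We have $\mathcal G_0\Omega=0$, $A\Omega=0$ and $\|\xi'-\Omega\|\le CN^{-1/16}$. Hence $\Xi_0-\Omega$ and $F_1$ are $O(N^{-1/16+\delta})$ in $\mathcal X^+$ and $\mathcal Y$, respectively.

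Each of the finitely many further steps loses at most $N^\delta$. For small $\delta$ we get $\|\widetilde\Phi-\Omega\|\le CN^{-1/17}$, and (5.9) gives the claim.

(b) Take $S_0=1$ and $n_0=2$. Choose a symmetric, normalized $\psi\in C_c^\infty(\mathbb R^6)$ and $s>0$ with

$$e^{-is(-\Delta+w(x-y))}\psi\ne e^{is\Delta}\psi.$$

Let $\chi(0)=\xi$ be the normalization of $(q\otimes q)N^3\psi(N\cdot)$. This vector is tame and differs from $N^3\psi(N\cdot)$ by $o(1)$.

By (5.8), $\|\mathsf w(\widetilde\Phi-\mathcal U_0\xi)\|\le CN^{\gamma(n_0-1/2)}$. So the two-particle component of $S^*\chi(t)$ equals $\mathcal U_0(t)\xi+o(1)$. On the other hand, $S^*\mathbb U(t)\xi=\Gamma(u(t))\xi$.

At time $t=s/N^2$ the bounded operator $B$ is negligible. After rescaling, the two vectors converge to the two different limits displayed above. ∎

## Appendix A. Derivation of the Excitation Hamiltonian

Let $\mathfrak U_N\Psi=\chi$ be the map (1.2). By the definition of $W$,

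$$H_N=\sum_jh_j+\lambda\sum_{i<j}W(x_i,x_j).$$

The propagator of $h$ transports $\varphi$, so the first sum contributes $d\Gamma(h)$ to the generator of $\chi$.

On the truncated excitation space we have $\mathfrak U_{N-1}a_x\mathfrak U_N^*=\varphi(x)\sqrt{N-\mathcal N}+c_x$. Applying this twice gives

$$P_{xy}:=\mathfrak U_{N-2}\,a_xa_y\,\mathfrak U_N^*=\lambda^{-1}\rho(\mathcal N)\rho(\mathcal N-1)\varphi\varphi+\lambda^{-1/2}\rho(\mathcal N)L_{xy}+c_xc_y.\tag{A.1}$$

We use the right side to define $P$ on all of $\mathcal F$. Then $i\partial_t\chi=\mathbb H\chi$, with $\mathbb H=d\Gamma(h)+\frac\lambda2\int WP^*P$.

Since $\lambda^{1/2}P=\lambda^{-1/2}f\varphi\varphi+D$, we obtain

$$\frac\lambda2\int WP^*P=\frac1{2\lambda}\int Wf^2|\varphi\varphi|^2+\lambda^{-1/2}\operatorname{Re}\int Wf\,\overline{\varphi\varphi}\,D+\frac12\int WD^*D.$$

Now $Wf=\widetilde W-\lambda\omega W_0$. Moreover, $\int\widetilde W(x,y)|\varphi(y)|^2dy=0$ and $\int\overline{\varphi(x)}c_x\,dx=0$. These identities give

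$$\lambda^{-1/2}\operatorname{Re}\int\widetilde W\,\overline{\varphi\varphi}\,D=\operatorname{Re}\int K_2\,a_x^*a_y^*+\int\widetilde W\omega|\varphi\varphi|^2,\qquad\frac12\int\widetilde WL^*L=d\Gamma(K_1).$$

The two scalar terms add up to

$$\frac1{2\lambda}\int Wf^2|\varphi\varphi|^2+\int\widetilde W\omega|\varphi\varphi|^2=\frac12\int\omega(\widetilde W-W_0f)|\varphi\varphi|^2=e.$$

This proves (2.7). ∎
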